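\documentclass[reqno]{amsart}
\usepackage{amssymb,amsmath,amsthm,hyperref}

\numberwithin{equation}{section}
\newtheorem{Theorem}{Theorem}
\numberwithin{Theorem}{section}
\newtheorem{Lemma}[Theorem]{Lemma}
\newtheorem{Proposition}[Theorem]{Proposition}
\newtheorem{Corollary}[Theorem]{Corollary}
\theoremstyle{remark}
\newtheorem{Remark}[Theorem]{Remark}
\newtheorem{Example}[Theorem]{Example}

\newcommand{\C}{{\mathbb C}}
\newcommand{\Q}{{\mathbb Q}}
\newcommand{\An}{{\mathbb A}}
\newcommand{\CC}{{\mathcal C}}
\newcommand{\CG}{{\mathcal G}}
\newcommand{\CO}{{\mathcal O}}
\newcommand{\CM}{{\mathcal M}}
\newcommand{\CB}{{\mathcal B}}
\newcommand{\CV}{{\mathcal V}}
\newcommand{\MS}{\operatorname{SS}}
\newcommand{\ord}{\operatorname{ord}}
\newcommand{\supp}{\operatorname{supp}}
\newcommand{\Fix}{\operatorname{Fix}}
\newcommand{\Gr}{\operatorname{Gr}}
\newcommand{\inn}{\operatorname{in}}
\newcommand{\out}{\operatorname{out}}

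\begin{document}

\title[Multiplicity of Topologically Trivial Families]{On the
Multiplicity of Topologically Trivial Families of Hypersurfaces}
\author{Claude}
\date{Autonomous unpublished manuscript}


\begin{abstract}
We prove Zariski's multiplicity conjecture for topologically trivial
families of hypersurface germs whose critical locus has dimension at most
two, and hence for all such families of reduced surfaces in $\C^3$ and
threefolds in $\C^4$. In every dimension, we show that the multiplicity is
constant along the strata of a topologically trivial stratification. The
main tool is a bound on the microsupport of the cohomology of contact loci.
It comes from a Floer-type continuation equation whose solutions are
controlled by linking numbers. We also prove Fern\'andez de Bobadilla's
conjecture that an irreducible critical curve with constant Milnor fiber
cohomology is smooth.
\end{abstract}

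\maketitle

\tableofcontents

\section{Introduction}
\label{sec:intro}

This paper concerns the multiplicity of complex hypersurfaces with
non-isolated singularities. Zariski asked in \cite{Za} whether the
multiplicity of a hypersurface germ is determined by its embedded topology.
The version of this question for families, known as the multiplicity
conjecture for families, asserts that a topologically trivial family of
germs has constant multiplicity; see \cite{Ey}. We prove it whenever the
critical locus of the germs has dimension at most two (Theorem
\ref{thm:main}). This settles the conjecture for reduced hypersurfaces in
$\C^3$ and $\C^4$. With no restriction on dimensions, we prove that the
multiplicity is constant along the strata of any topologically trivial
stratification (Theorem \ref{thm:strat}).

For isolated singularities the conjecture is a theorem of Fern\'andez de
Bobadilla and Pe\l ka, \cite{FP}. Their proof builds on McLean's discovery,
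\cite{McL}, that the multiplicity is the least $m$ for which the $m$th
iterate of the monodromy has non-zero Floer homology. Certain families of
non-isolated singularities, such as those with constant L\^e numbers, can
be reduced to the isolated case; see \cite{ER,Ma95}. A general trivial
family is not of this kind. Its critical locus can be a singular curve in
the special member and a smooth curve in all the others, \cite{Fe}.

Two difficulties arise for non-isolated singularities. First, the
singularities reach the boundary of the Milnor ball, so the monodromy is
not trivial near the boundary of the fiber and the Floer theory of
\cite{FP,McL} does not apply as it stands. We use instead the contact loci
of Denef and Loeser, \cite{DL}, whose cohomology forms a constructible
complex $\CC_m$ on the hypersurface. For isolated singularities these loci
are the algebraic counterpart of Floer homology proposed in \cite{BFLN};
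see also \cite{BL}. That comparison motivates our approach but is not used.
We show directly that the microsupport of $\CC_m$ lies in that of the
nearby cycles (Theorem \ref{thm:SS}). Second, we need $\CC_m$ to be locally
constant wherever the hypersurface is topologically a product. This
requires knowing that the locus along which it is a product is smooth. For
critical curves, such smoothness was conjectured by Fern\'andez de
Bobadilla; see \cite{Fe,HM}. We deduce it (Corollary \ref{cor:Bob}) from a
normality theorem of Schnell and Yang, \cite{SY}.

The microsupport bound rests on the idea behind the linking number
filtration of Ginzburg and Shon, \cite[Sect.\ 5]{GS}. They observe that
when a Floer equation is holomorphic near a divisor, positivity of
intersections lets the linking number control its solutions, whatever the
equation is elsewhere. The same holds for continuation equations, so the
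part of the homology with a given linking number is a deformation
invariant. In our setting the $m$th contact locus consists of jets of small
disks whose boundaries link the hypersurface $\{f=0\}$ exactly $m$ times.
We move the centers of these disks by a continuation equation which is
holomorphic in the direction normal to the divisors $\{f=wz^m\}$, where $z$
is the coordinate on the disk and $w$ is close to $1$. Vanishing of the
linking numbers with these divisors gives the one non-linear estimate that
we need.

We do not settle the conjecture completely. When the critical locus has
dimension three or more, we only treat trivializations compatible with a
stratification; see Remark \ref{rmk:limits}. Nor do we address Zariski's
question for two germs which are not joined by a family.

Section \ref{sec:prelim} fixes notation and lists the facts from sheaf
theory that we use. In Section \ref{sec:contact} we introduce the complexes
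$\CC_m$ and the continuation equation, and bound the microsupport. Section
\ref{sec:equising} deals with points near which a hypersurface is
topologically a product. The two equimultiplicity theorems are stated and
proved in Section \ref{sec:Zariski}.

\section{Preliminaries}
\label{sec:prelim}

\subsection{Conventions}
\label{sec:conv}

We denote by $U$ an open subset of $\C^n$ and by $f\colon U\to\C$ a
holomorphic function which is nowhere locally constant. Set
$V=V(f)=f^{-1}(0)$. The \emph{critical locus} $\Sigma=\Sigma(f)$ is the set
of critical points of $f$ in $V$; there are no other critical points near
$V$. The \emph{multiplicity} $\ord_xf$ is the order of vanishing of $f$ at
$x$. For reduced $f$ it is the multiplicity of $V$ at $x$. The closed ball
of radius $\rho$ about the origin is $B_\rho$. Dimensions are complex
unless we say otherwise.

Cohomology means sheaf cohomology with rational coefficients. We use its
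continuity: the cohomology of a closed subset of a metrizable space is the
direct limit of the cohomology of its neighborhoods, and likewise for
pairs. Constructible complexes are bounded and complex analytically
constructible. For a locally closed set $A$, we write $\CG_A$ for the
extension by zero of $\CG|_A$. We call $\CG$ \emph{locally constant on $A$}
if the cohomology sheaves of $\CG|_A$ are locally constant.

Suppose that $0\in V$ and let $(y,t)$ be coordinates on
$\C^{n-k}\times\C^k$. A \emph{topological trivialization of $V$ over $t$}
is an open topological embedding
$$
h\colon W\times T\to U,\qquad h(y,t)=(h_t(y),t),
$$
where $W$ and $T$ are open balls about the origin, such that
$$
h_0=\mathrm{id},\qquad h_t(0)=0,\qquad h^{-1}(V)=(V\cap W)\times T .
$$
The sets $h(\{y\}\times T)$ are its \emph{leaves}.

\subsection{Vanishing cycles and microsupport}
\label{sec:micro}

For a holomorphic function $t$, let $\psi_t$ and $\phi_t$ be the functors
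of nearby and vanishing cycles. We abbreviate $\psi_f\Q$ and $\phi_f\Q$ as
$\Psi_f$ and $\Phi_f$. These complexes are perverse after a shift by $n-1$,
and there is an exact triangle $\Q_V\to\Psi_f\to\Phi_f$. The microsupport
of a constructible complex $\CG$ is denoted by $\MS(\CG)\subset T^*U$. We
rely on the following four facts.

\smallskip
(F1) Let $t(0)=0$. For small $\rho$ and $0<|\delta|\ll\rho$, we have
\begin{align*}
H^*\big(B_\rho\cap\{|t|\leq|\delta|\};\CG\big)&=H^*(\CG_0),\\
H^*\big(B_\rho\cap\{t=\delta\};\CG\big)&=H^*\big((\psi_t\CG)_0\big),
\end{align*}
compatibly with decreasing $\rho$. The restriction from the first group to
the second is an isomorphism if and only if $(\phi_t\CG)_0=0$. See
\cite{Di,KS}.

\smallskip
(F2) In an exact triangle, the microsupport of each term lies in the union
of the microsupports of the other two. If $\nu$ is a proper holomorphic map
of manifolds and $p\in\MS(R\nu_*\CG)$, then $\nu^*p\in\MS(\CG)$ at some
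point of the fiber. If $\CG$ is supported on a closed submanifold $S$, then
$\MS(\CG)$ is the inverse image of $\MS(\CG|_S)$ under $T^*U|_S\to T^*S$.
In this case $\CG$ is locally constant on $S$ if and only if $\MS(\CG)$
lies in the conormal bundle $T^*_SU$. See \cite[Sect.\ 5.1 and 5.4]{KS}.

\smallskip
(F3) For every holomorphic function $t$,
$$
\{x\mid d_xt\in\MS(\CG)\}=\bigcup_{c\in\C}\supp\phi_{t-c}\CG .
$$
This is a theorem of Massey, \cite{Ma01,Ma04}.

\smallskip
(F4) Let $\Lambda_f$ be the part over $V$ of the closure of
$\{(x,\lambda\, d_xf)\mid x\in U,\ \lambda\in\C\}$ in $T^*U$. Then
$$
\MS(\Psi_f)=\Lambda_f\quad\textrm{and}\quad\MS(\Phi_f)=\Lambda_f|_\Sigma .
$$
This follows from the formulas for the characteristic cycles in \cite{BMM}
and \cite[Sect.\ 2]{PP}, since the microsupport of a perverse sheaf is the
support of its characteristic cycle. In particular, $\supp\Phi_f=\Sigma$
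and $\MS(\Q_V)\subset\Lambda_f$.

\smallskip
Let $t$ be the last coordinate on $\C^n$, and let $\nabla'f$ be the vector
of the remaining partial derivatives. It is immediate from the definition
that $(x,dt)\notin\Lambda_f$, for $x\in V$, implies an inequality
\begin{equation}
\label{eq:Thom}
|\partial_tf|\leq C\,|\nabla'f|\quad\textrm{near } x .
\end{equation}

\begin{Lemma}
\label{lemma:top}
{\rm (i)} Let $f'$ be holomorphic on $U'$ and let $h\colon U'\to U$ be an
open topological embedding with $h^{-1}(V(f))=V(f')$. Assume that
$f\circ h$ and $f'$ are homotopic as maps $U'\setminus V(f')\to\C^*$. Then
$h^*\Psi_f\cong\Psi_{f'}$ and $h^*\Phi_f\cong\Phi_{f'}$. In particular,
$h^{-1}(\Sigma(f))=\Sigma(f')$.

{\rm (ii)} Let $h$ be a topological trivialization of $V$ over $t$, and let
$\ell$ be a non-zero linear function of $t$. If $\CG$ is constructible and
locally constant on every leaf, then $d\ell\notin\MS(\CG)$ at all points of
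the image of $h$. Moreover, $d\ell\notin\Lambda_f$ at these points.
\end{Lemma}

\begin{proof}
The map $\Q_V\to\Psi_f$ is defined in terms of the pair $(U,V)$ and the
covering of $U\setminus V$ induced by $f$ from $\exp\colon\C\to\C^*$.
Homotopic maps induce isomorphic coverings, which proves (i).

In (ii), the complex $h^*\CG$ is pulled back from $W$ because $T$ is a
ball; see \cite[Sect.\ 2.7]{KS}. The functor $\phi_{\ell-c}$ is defined
topologically and $\ell\circ h=\ell$. Hence $\phi_{\ell-c}\CG=0$ for all
$c$, and (F3) applies. By (i), with $f'(y,t)=f(y,0)$, we may take
$\CG=\Psi_f$. The last assertion now follows from (F4).
\end{proof}

\section{Contact loci and the linking number}
\label{sec:contact}

\subsection{Definition of the contact complexes}
\label{sec:contact-def}

Fix $m\geq1$. Let $J$ be the space of polynomials
$P(z)=p_1z+\dots+p_mz^m$ with $p_i\in\C^n$, and let $|P|$ be the norm of
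the vector of coefficients. A pair $(x,P)$ is the $m$-jet of a holomorphic
disk with center $x$. The \emph{$m$th contact locus} is
$$
Z=\big\{(x,P)\in U\times J\mid f(x+P(z))\equiv z^m \bmod z^{m+1}\big\}.
$$
The boundary of a small disk with jet in $Z$ has linking number $m$ with
$V$. Let $\pi\colon Z\to U$ be the projection, and set
$$
\CC_m(f)=R\pi_!\Q,\qquad Z_A=\pi^{-1}(A).
$$
Then $H^*(A;\CC_m(f))=H^*_c(Z_A)$ for compact $A$. The equations of $Z$ are
polynomial in $P$. Compactifying $J$ to a projective space, we see that
$\CC_m(f)$ is constructible. Its support lies in $V$, and it does not
depend on the choice of holomorphic coordinates.

\begin{Example}
\label{ex:stalks}
If $\ord_xf>m$, then $Z_x$ is empty. If $\ord_xf=m$ and $f_{[m]}$ is the
initial form of $f$ at $x$, then
\begin{equation}
\label{eq:cone}
Z_x=\{f_{[m]}=1\}\times\C^{n(m-1)},
\end{equation}
a non-empty complex manifold. Therefore, for $x\in V$,
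\begin{equation}
\label{eq:mult}
\ord_xf=\min\{m\mid \CC_m(f)_x\neq0\}.
\end{equation}
Near a point of $V\setminus\Sigma$ we can take $f$ as a coordinate. Hence
$Z$ is a bundle with fiber $\C^{m(n-1)}$ over $V\setminus\Sigma$, and
there $\CC_m(f)$ is a shift of the constant sheaf.
\end{Example}

We also need a relative version. Let $t$ be the last coordinate. Replacing
$J$ by its subspace $\{t\circ P=0\}$, we obtain a constructible complex
$\CC_m(f/t)$. Its restriction to a hyperplane $\{t=\delta\}$ is
$\CC_m(f|_{t=\delta})$.

\begin{Theorem}
\label{thm:SS}
For every $f$ and $m$, we have $\MS(\CC_m(f))\subset\Lambda_f$.
\end{Theorem}

The theorem is a consequence of the following statement.

\begin{Proposition}
\label{prop:cont}
Assume that $f(0)=0$ and that \eqref{eq:Thom} holds near the origin. Let
$\CC$ be either $\CC_m(f)$ or $\CC_m(f/t)$. Then $(\phi_t\CC)_0=0$.
\end{Proposition}

Indeed, let $x\in V$ and $(x,p)\notin\Lambda_f$. Then $p\neq0$, and $p=dt$
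in suitable linear coordinates. By \eqref{eq:Thom}, the proposition applies
at every point of $V$ near $x$. Thus all the complexes
$\phi_{t-c}\CC_m(f)$ vanish near $x$, and $(x,p)\notin\MS(\CC_m(f))$ by
(F3).

The rest of this section is devoted to the proof of Proposition
\ref{prop:cont}. The symbols $J$ and $Z$ refer to whichever of the two
versions is under consideration.

\subsection{The continuation equation}
\label{sec:equation}

For $r>0$, let $\An$ be the annulus of points $\zeta=re^{s+i\theta}$ with
$0\leq s\leq1$. Set $E=C^0(\An,\C^n)$. For $\eta\in E$, consider the
normalized Cauchy transform
$$
(\mathsf T\eta)(z)=\frac{1}{2\pi}\int_{\An}\eta(\zeta)\,
\frac{z}{z-\zeta}\,ds\,d\theta .
$$
This function is continuous on the Riemann sphere, is of class
$W^{1,q}_{\mathrm{loc}}$ for all finite $q$, and is holomorphic outside
$\An$. On $\An$ it satisfies
$(\partial_s+i\partial_\theta)\mathsf T\eta=\eta$. It vanishes at $0$, and
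its value at $\infty$ is the mean of $\eta$. We have
\begin{equation}
\label{eq:Cauchy}
|\mathsf T\eta|\leq C_0\|\eta\|,\qquad
|\mathsf T\eta(z)-\mathsf T\eta(\infty)|\leq\frac{2er}{|z|}\|\eta\|
\quad\textrm{for } |z|\geq 2er .
\end{equation}
By scaling, the constant $C_0$ is independent of $r$. The operator
$\eta\mapsto\mathsf T\eta|_\An$ on $E$ is compact.

Fix $\rho$ so small that (F1) holds for $\CC$ with the radii $\rho$ and
$\rho/2$, that \eqref{eq:Thom} holds on $B_{3\rho}$, and that $f$ has no
critical points in $B_{3\rho}\setminus V$. Then $\nabla'f\neq0$ on
$B_{3\rho}\setminus V$. Next fix $\delta\neq0$ as in (F1), with
\begin{equation}
\label{eq:delta}
2C_0(1+C)|\delta|\leq\rho/2 .
\end{equation}
Set
$$
A=B_\rho\cap\{|t|\leq|\delta|\},\qquad L=B_\rho\cap\{t=\delta\},
$$
and let $A^-$ and $L^-$ be the intersections of these sets with
$B_{\rho/2}$.

Let $R>0$; it will be chosen later. A superscript $R$ denotes the
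intersection with $\{|P|\leq R\}$. Pick $r_0>0$ such that
$|P(z)|\leq\rho$ whenever $|P|\leq R$ and $|z|\leq r_0$, and such that
\begin{equation}
\label{eq:r0}
\left|\frac{f(x+P(z))}{z^m}-1\right|\leq\frac18
\quad\textrm{for } (x,P)\in Z_A^R \textrm{ and } |z|=r_0 .
\end{equation}
This is possible since $Z_A^R$ is compact. The radius $r\ll r_0$ is always
chosen last.

Let $\chi\colon\An\times\C^n\to[0,1]$ be a continuous function with compact
support in $\{(z,p)\mid |p|<3\rho,\ f(p)\neq0\}$ such that
$$
\chi(z,p)=1\quad\textrm{when } |p|\leq2\rho \textrm{ and }
|f(p)/z^m-1|\leq1/2 .
$$
Define a continuous vector field by
$$
\xi(z,p)=\left(-\chi(z,p)\,\partial_tf(p)\,
\frac{\overline{\nabla'f(p)}}{|\nabla'f(p)|^2}\,,\ 1\right)
\in\C^{n-1}\times\C .
$$
Then $|\xi|\leq1+C$ and $dt(\xi)=1$ everywhere, and $df(\xi)=0$ wherever
$\chi=1$.

Set $Y=\C^n\times J$ and $Y_R=B_\rho\times\{|P|\leq R\}$. To
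$\tau\in[0,1]$, $(x,P)\in Y_R$ and $v\in E$ we associate
$$
\eta(z)=\tau\,(\delta-t(x))\,\xi(z,v(z)),\qquad u=x+P+\mathsf T\eta ,
$$
and we put $K(\tau,x,P,v)=u|_\An$. The map $K$ is continuous and has
relatively compact image in $E$. Hence
$$
\Fix=\{(\tau,x,P,v)\mid v=K(\tau,x,P,v)\}
$$
is compact. For a point of $\Fix$, the map $u\colon\C\to\C^n$ is
holomorphic outside $\An$, and on $\An$ it solves the \emph{continuation
equation}
\begin{equation}
\label{eq:Floer}
\partial_su+i\partial_\theta u=\tau\,(\delta-t(x))\,\xi(z,u).
\end{equation}

There are two continuous evaluation maps $\Fix\to Y$. The first one,
$\inn$, is the $m$-jet of $u$ at $0$; its center is $x$. (The last
component of $\eta$ is constant, so the last component of $\mathsf T\eta$
vanishes for $|z|<r$. Thus $\inn$ takes values in $Y$ in the relative case
too.) The second one is
$$
\out=(x',P),\qquad x'=x+\mathsf T\eta(\infty).
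$$
We have $t(x')=(1-\tau)t(x)+\tau\delta$. For $x\in A^-$, \eqref{eq:Cauchy}
and \eqref{eq:delta} give $|\mathsf T\eta|\leq\rho/2$. Consequently
$|u|\leq2\rho$ on the disk $D=\{|z|\leq r_0\}$, and
\begin{equation}
\label{eq:centers}
x'\in A;\qquad x'\in L\ \textrm{ if }\ \tau=1\ \textrm{ or }\ x\in L^- .
\end{equation}

Suppose that $\inn\in Z_{A^-}$. Then
$$
g(z)=f(u(z))/z^m
$$
is continuous on $D$, holomorphic near $0$, and $g(0)=1$. Let
$\CM\subset\Fix$ be the compact set defined by the conditions
\begin{equation}
\label{eq:M}
\inn\in Z_{A^-}\quad\textrm{and}\quad |g-1|\leq1/4\ \textrm{ on }\partial D .
\end{equation}
The next lemma is the linking number argument of \cite{GS} in our setting.

\begin{Lemma}
\label{lemma:link}
For every point of $\CM$, we have $|g(z)-1|\leq|z|/(4r_0)$ on $D$.
\end{Lemma}

\begin{proof}
Let $O$ be the set of interior points of $D$ where $|g-1|<1/2$. On
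$O\cap\An$ we have $\chi(z,u(z))=1$, and hence $df(\xi)=0$. By
\eqref{eq:Floer}, $\bar\partial(f\circ u)=0$ almost everywhere on $O$. Thus
$g$ is holomorphic on $O$.

Let $1/4<|w-1|<1/2$. The linking number of the graph of $u|_{\partial D}$
with the divisor $\{f=wz^m\}$ is, by definition, the winding number of
$f(u)-wz^m$. After we discard the contribution $m$ of the point $z=0$, this
is the winding number of $g|_{\partial D}$ about $w$. It is zero by
\eqref{eq:M}. On the other hand, $g^{-1}(w)$ is a compact subset of $O$.
The function $g$ is not identically $w$ on a component of $O$, for such a
component would be open and closed in $D$. Therefore $g^{-1}(w)$ is finite
and each of its points has positive local degree. It follows that
$g^{-1}(w)$ is empty.

Since $g(D)$ is connected and contains $1$, we conclude that
$|g-1|\leq1/4$ on $D$. Thus $g$ is holomorphic in the interior of $D$, and
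the Schwarz lemma gives the estimate.
\end{proof}

\begin{Lemma}
\label{lemma:near}
Let $N$ be a neighborhood of $Z_A^R$ in $Y$. For all sufficiently small
$r$, we have $\out(\CM)\subset N$, and $\CM$ is open and closed in
$\inn^{-1}(Z_{A^-})$.
\end{Lemma}

\begin{proof}
Take a sequence $r_j\to0$ and a point of $\CM$ for each $r_j$. After
passing to a subsequence, $(x_j',P_j)$ converges to some $(x',P)$ with
$x'\in A$. By \eqref{eq:Cauchy}, $u_j\to x'+P$ uniformly on compact subsets
of $D\setminus\{0\}$. Lemma \ref{lemma:link} gives
$$
|f(x'+P(z))-z^m|\leq|z|^{m+1}/(4r_0)\quad\textrm{on } D .
$$
Hence $(x',P)\in Z_A^R$, which proves the first assertion. By
\eqref{eq:r0}, we also have $|g_j-1|<1/4$ on $\partial D$ for large $j$. So
for small $r$ the inequality in \eqref{eq:M} is strict on all of $\CM$.
This proves the second assertion.
\end{proof}

Combining the lemma with \eqref{eq:centers} and compactness, we see that
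the part of $\CM$ where $\tau=1$ or $x\in L^-$ is mapped by $\out$ into any
given neighborhood of $Z_L^R$, once $r$ is small.

\subsection{Counting solutions}
\label{sec:count}

We count solutions by the Leray--Schauder degree, so no transversality is
needed. Let $d$ be the real dimension of $Y$, let $\Fix_\tau$ be the slice
of $\Fix$ over $\tau$, and let $\partial\Fix$ be the part of $\Fix$ over
$\partial Y_R$. There are linear functionals
$$
\int_\tau\colon H^d(\Fix_\tau,\partial\Fix_\tau)\to\Q
$$
with two properties. For $\gamma\in H^d(\Fix,\partial\Fix)$, the number
$\int_\tau\gamma$ is independent of $\tau$. For $\tau=0$, where $K$ does
not depend on $v$ and $\Fix_0=Y_R$, the functional is evaluation on the
fundamental class.

These functionals are a form of Dold's fixed point transfer, \cite{Do}, and
are constructed as follows. Extend $\gamma$ to a neighborhood of the fixed
point set. Approximate $K$ uniformly by a bounded map $K'$ with values in a
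finite-dimensional subspace $E'\subset E$. Since $K$ has relatively compact
image, the fixed points of $K'$ lie in that neighborhood when the
approximation is close enough. With $o$ the orientation class of
$(E',E'\setminus0)$, set
$$
\int_\tau\gamma=\big\langle\gamma\smile(v-K'_\tau)^*o,\,
[Y_R\times E']\big\rangle .
$$
Linear homotopies between approximations show that this is independent of
the choices. Both properties are clear from the formula.

\begin{proof}[Proof of Proposition \ref{prop:cont}]
By (F1), the restrictions
$$
H_c^*(Z_A)\to H_c^*(Z_{A^-})\quad\textrm{and}\quad
H_c^*(Z_L)\to H_c^*(Z_{L^-})
$$
are isomorphisms of finite-dimensional spaces. We must show that
$H^*_c(Z_A)\to H^*_c(Z_L)$ is an isomorphism. Recall that, by Alexander
duality, the cup product identifies $H^k(Y,Y\setminus Q)$ with the dual of
$H_c^{d-k}(Q)$ for every closed set $Q\subset Y$. Note also that
$H_c^*(Z_A)$ is the direct limit over $R$ of the groups
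$H^*(Z_A^R,\partial Z_A^R)$, where $\partial Z_A^R$ is the part with
$|P|=R$, and similarly for $L$.

{\bf Step 1.} Let $\alpha\in H^k(Y,Y\setminus Z_{A^-})$ and
$\beta\in H^{d-k}_c(Z_A)$. Choose $R$ so that $\beta$ comes from
$H^{d-k}(Z_A^R,\partial Z_A^R)$. Extend it to a class
$\tilde\beta\in H^{d-k}(N,N\cap\{|P|=R\})$, where $N$ is an open
neighborhood of $Z_A^R$ in $\{|P|\leq R\}$. Take $r$ as in Lemma
\ref{lemma:near}.

The class $\inn^*\alpha$ is supported on $\inn^{-1}(Z_{A^-})$. As $\CM$ is
open and closed in this set, $\inn^*\alpha$ has a well-defined component
supported on $\CM$. The class $\out^*\tilde\beta$ is defined near $\CM$,
relative to $\{|P|=R\}$, and $\CM$ avoids $\{|x|=\rho\}$. By excision, the
product of the two classes is an element
$\gamma\in H^d(\Fix,\partial\Fix)$. Set
$I_\tau(\alpha,\beta)=\int_\tau\gamma$. For $\tau=0$ we have $u=x+P$, both
evaluation maps are the inclusion $Y_R\subset Y$, and the slice of $\CM$ is
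$Z_{A^-}^R$ by \eqref{eq:r0}. Therefore
\begin{equation}
\label{eq:I}
I_1(\alpha,\beta)=I_0(\alpha,\beta)
=\big\langle\alpha,\beta|_{Z_{A^-}}\big\rangle .
\end{equation}

{\bf Step 2.} We prove injectivity. Suppose that $\beta$ restricts to zero
on $Z_L$. By increasing $R$, we may assume that it already restricts to
zero in $H^*(Z_L^R,\partial Z_L^R)$. Then $\tilde\beta$ vanishes, as a
relative class, on a neighborhood of $Z_L^R$. For small $r$, the slice
$\tau=1$ of $\CM$ is mapped by $\out$ into this neighborhood. Hence
$I_1(\alpha,\beta)=0$ for every $\alpha$. By \eqref{eq:I} and duality,
$\beta|_{Z_{A^-}}=0$, and so $\beta=0$.

{\bf Step 3.} We prove surjectivity. By duality, it suffices to show that
$$
H^*(Y,Y\setminus Z_{L^-})\to H^*(Y,Y\setminus Z_{A^-})
$$
is injective. Let $\alpha$ lie in its kernel, and let
$\beta\in H_c^*(Z_L)$ be a class of complementary degree. Extend $\beta$ to
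a relative class $\tilde\beta$ on a neighborhood $N$ of $Z_L^R$. For small
$r$, the part of $\CM$ with $x\in L^-$ is mapped by $\out$ into $N$ for all
$\tau$. We can therefore repeat Step 1 with this part in place of $\CM$,
and we obtain
$$
I_1(\alpha,\beta)=\big\langle\alpha,\beta|_{Z_{L^-}}\big\rangle .
$$
For $\tau=1$, however, the entire slice of $\CM$ is mapped into $N$. Thus
$I_1(\alpha,\beta)$ does not change if we first enlarge the support of
$\alpha$ to $Z_{A^-}$. This turns $\alpha$ into zero, so
$I_1(\alpha,\beta)=0$. Since $\beta$ is arbitrary, $\alpha=0$.
\end{proof}

\begin{Example}
\label{ex:Perazzo}
Theorem \ref{thm:SS} alone does not make the multiplicity persist.
Consider the Perazzo cubic $f=x_0y_0^2+x_1y_0y_1+x_2y_1^2$ on $\C^5$. Its
partial derivatives satisfy $f_{x_0}f_{x_2}=f_{x_1}^2$, so a generic
covector at the origin is not in $\Lambda_f$. Yet the origin is the only
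point of multiplicity three. To use the theorem, we also need to control
$\CC_m(f)$ at the neighboring singular points.
\end{Example}

\section{Equisingular points of the critical locus}
\label{sec:equising}

In this section we show that, when $\dim\Sigma\leq2$, the complexes
$\CC_m(f)$ are locally constant in every direction in which $V$ is
topologically a product.

\subsection{A normal constituent of the vanishing cycles}
\label{sec:normal}

By a \emph{constituent} of $\Phi_f$ at $x$ we mean a simple subquotient of
the perverse sheaf $\Phi_f[n-1]$ on a small neighborhood of $x$, with $x$
in its support. The following lemma is a local form of the theorem of
Schnell and Yang that the center of minimal exponent is normal, \cite{SY}.
That theorem extends Kawamata's result on minimal log canonical centers,
\cite{Ka}. We include the argument in the form that we need.

\begin{Lemma}
\label{lemma:normal}
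For every $x\in\Sigma$, some constituent of $\Phi_f$ at $x$ has support
which is normal at $x$.
\end{Lemma}

We use the following facts from Saito's theory, \cite{Sa88,Sa91}. Let
$\CB=\bigoplus_{i\geq0}\CO\,\partial^i\mathbf e$ be the direct image of the
$\mathcal D$-module $\CO$ under the graph embedding of $f$, where
$\partial$ is the derivative in the added variable. It is filtered by
$F_p\CB=\bigoplus_{i\leq p}\CO\,\partial^i\mathbf e$. It also carries the
decreasing, discretely indexed Kashiwara--Malgrange filtration $\CV^a$,
with $\mathbf e\in\CV^{>0}$ and $\partial\CV^a\subset\CV^{a-1}$.

\smallskip
(H1) The $\mathcal D$-module corresponding to $\Phi_f[n-1]$ is
$\bigoplus_{0\leq a<1}\Gr_\CV^a\CB$. Let $W$ be its monodromy filtration.
With the filtration induced by $F$, up to a shift of indices, the graded
pieces $\Gr^W_l$ of the summand $a=0$ and of the sum of the other summands
underlie polarizable Hodge modules. A polarizable Hodge module is a direct
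sum of Hodge modules with irreducible strict supports.

\smallskip
(H2) Let $\mathcal N$ be a polarizable Hodge module with strict support
$X$, and let $F_{p-1}\mathcal N=0$. Then $F_p\mathcal N$ is a torsion-free
$\CO_X$-module. It is the direct image of a coherent sheaf on a resolution
of $X$, and hence a module over the normalization of $\CO_X$.

\begin{proof}[Proof of Lemma \ref{lemma:normal}]
We work with stalks at $x$. Let $I_{p,a}\subset\CO$ be the image of
$F_p\cap\CV^a$ in $\Gr^F_p\CB=\CO$, and define $I_{p,>a}$ in the same way.
Then
$$
\Gr^F_p\Gr^a_\CV\CB=I_{p,a}/I_{p,>a}.
$$
Since $x\in\supp\Phi_f$, this module is non-zero for some $p\geq0$ and
$a\in[0,1)$. Take such a pair with $p+a$ minimal. We have $I_{0,0}=\CO$.
Moreover, $I_{q,1}=\CO$ implies $I_{q+1,0}=\CO$, by applying $\partial$. As
there are no jumps before $p+a$, induction gives $I_{p,a}=\CO$. Minimality
also gives $F_{p-1}\Gr_\CV^{b}\CB=0$ for all $b\in[0,1)$. Hence
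$$
F_p\Gr_\CV^a\CB=\CO/I_{p,>a}
$$
is a non-zero cyclic module.

Let $l$ be the least integer such that $W_l$ contains this module. Then its
quotient $G=F_p\Gr^W_l\Gr^a_\CV\CB$ is non-zero and cyclic. A cyclic module
over a local ring is indecomposable. By (H1), $G$ is therefore a direct
summand of $F_p\mathcal N$, where $\mathcal N$ has strict support $X$ and
$F_{p-1}\mathcal N=0$. Here $X$ is irreducible at $x$ and is the support of
a constituent of $\Phi_f$.

By (H2), $G$ is torsion free over $\CO_X$, and so $G\cong\CO_X$. The
projection $F_p\mathcal N\to G$ is linear over the field of fractions of
$\CO_X$. Thus $G$, like $F_p\mathcal N$, is stable under multiplication by
the normalization of $\CO_X$. It follows that $\CO_X$ equals its
normalization.
\end{proof}

\subsection{Constant vanishing cycles}
\label{sec:constant}

Let $S\subset U$ be a closed complex submanifold. We call a constructible
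complex $\CG$ \emph{regular along $S$} if $\MS(\CG)|_S\subset T^*_SU$. By
(F2), when two terms of an exact triangle are regular, so is the third.
Furthermore, a complex supported on $S$ is regular if and only if it is
locally constant on $S$.

\begin{Lemma}
\label{lemma:regular}
Set $\CC=\CC_m(f)$. Assume that $S\subset\Sigma$ and that the complexes
$\Phi_f$, $\Q_\Sigma$ and $\CC_{\Sigma\setminus S}$ are regular along $S$.
Then $\CC$ is locally constant on $S$.
\end{Lemma}

\begin{proof}
By (F4), $\Lambda_f|_S\subset T^*_SU$. Hence $\Q_V$ is regular, and so is
$\CC$ by Theorem \ref{thm:SS}. Then $\Q_{V\setminus\Sigma}$ is regular, and
by Example \ref{ex:stalks} so is $\CC_{V\setminus\Sigma}$. The triangles
$$
\CC_{V\setminus\Sigma}\to\CC\to\CC_\Sigma\quad\textrm{and}\quad
\CC_{\Sigma\setminus S}\to\CC_\Sigma\to\CC_S
$$
now show that $\CC_S$ is regular.
\end{proof}

We use two classical facts about surfaces. A normal complex surface which
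is a topological manifold is smooth, by Mumford's theorem, \cite{Mu}. A
curve $S$ in a smooth surface $X$ is smooth at every point where the pair
$(X,S)$ is locally homeomorphic to $(\C^2,\C)$, because the link of a
singular plane branch is knotted.

\begin{Proposition}
\label{prop:top-stratum}
Assume that, near a point $x$, the set $\Sigma$ is a topological manifold
of real dimension two or four and $\Phi_f$ is locally constant on $\Sigma$.
Then $\Sigma$ is smooth at $x$, and every $\CC_m(f)$ is locally constant on
$\Sigma$ near $x$.
\end{Proposition}

\begin{proof}
Near $x$, the perverse sheaf $\Phi_f[n-1]$ is a direct sum of copies of
$\Q_\Sigma[\dim\Sigma]$. The latter is the intersection complex of
$\Sigma$, since $\Sigma$ is a topological manifold. So every constituent
has support $\Sigma$, and $\Sigma$ is normal at $x$ by Lemma
\ref{lemma:normal}. A normal curve is smooth, and for a surface we apply
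Mumford's theorem. It remains to use Lemma \ref{lemma:regular} with
$S=\Sigma$.
\end{proof}

The case of curves is Fern\'andez de Bobadilla's conjecture. Special cases
were proved by Hepler and Massey, \cite{HM}, where its cohomological
formulation is discussed.

\begin{Corollary}
\label{cor:Bob}
Assume that the germ of $\Sigma$ at $x$ is an irreducible curve, and that
the Milnor fiber of $f$ at $x$ has the same Betti numbers as the Milnor
fibers at the nearby points of $\Sigma$. Then $\Sigma$ is smooth at $x$.
\end{Corollary}

\begin{proof}
An irreducible curve germ is a topological disk. The perverse sheaf
$\Phi_f[n-1]$ has cohomology only in degrees $-1$ and $0$, and near $x$ its
cohomology in degree $0$ is supported at $x$. By hypothesis, this
cohomology is zero. By the cosupport condition, the stalk at $x$ in degree
$-1$ injects into the nearby stalk, and by hypothesis the two have the same
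rank. So $\Phi_f$ is locally constant on $\Sigma$, and Proposition
\ref{prop:top-stratum} applies.
\end{proof}

\subsection{Flows preserving the hypersurface}
\label{sec:flows}

\begin{Proposition}
\label{prop:flow}
Assume that $\dim\Sigma\leq2$. Then every $\CC_m(f)$ is locally constant
along the orbits of any continuous local flow on $U$ which preserves $V$.
\end{Proposition}

\begin{proof}
By Lemma \ref{lemma:top}(i), the flow preserves $\Sigma$ and, locally, the
isomorphism class of $\Phi_f$. Let $\Sigma^\circ\subset\Sigma$ be the open
set of points which satisfy the hypothesis of Proposition
\ref{prop:top-stratum}, and let $S=\Sigma\setminus\Sigma^\circ$. The sets
$U\setminus V$, $V\setminus\Sigma$, $\Sigma^\circ$ and $S$ are invariant,
and $\CC=\CC_m(f)$ is locally constant on the first three. It remains to
show that $\CC$ is locally constant on $S$ near every point $x\in S$ which
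is not fixed by the flow.

{\bf Step 1.} We describe the topology near $x$. Choose a Whitney
stratification of $U$ with connected strata, compatible with $V$ and
$\Sigma$, such that $\Phi_f$ is locally constant on the strata. By local
topological triviality, $\Sigma^\circ$ is a union of strata. It contains
every stratum of positive dimension which is open in $\Sigma$. So $S$ is a
closed union of strata of dimension at most one.

The orbit of $x$ is connected and is not a point. Hence it contains a point
$x'$ of a one-dimensional stratum. This stratum is not open in $\Sigma$.
Near $x'$, the set $\Sigma$ is thus homeomorphic to the product of $S$ with
a normal slice, which is a germ of a complex curve. Transporting this
description by the flow, we find that, near $x$:
\begin{itemize}
\item $S$ is an irreducible curve, and $\Phi_f$ is locally constant on $S$;
\item $\Sigma$ is a finite union of closed sets $\Sigma_i$ which meet
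pairwise in $S$, and each pair $(\Sigma_i,S)$ is homeomorphic to
$(\C^2,\C)$.
\end{itemize}
Since $\Sigma\setminus S=\Sigma^\circ$ is smooth, the sets $\Sigma_i$ are
the irreducible components of $\Sigma$. Call a constructible complex on
$\Sigma$ \emph{adapted} if it is locally constant on $S$ and on
$\Sigma\setminus S$.

{\bf Step 2.} We show that $S$ is smooth at $x$. Because of the product
structure, the derived direct image of a local system on
$\Sigma\setminus S$ is adapted. By the gluing construction of \cite{BBD},
an adapted perverse sheaf therefore has a composition series whose factors
are shifted local systems on $S$ or intermediate extensions from
$\Sigma\setminus S$. The complex $\Phi_f$ is adapted, so the support of
each of its constituents is $S$ or one of the $\Sigma_i$.

By Lemma \ref{lemma:normal}, one of these sets is normal at $x$. If it is
$S$, we are done. If it is $\Sigma_i$, then $\Sigma_i$ is smooth by
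Mumford's theorem, and $S$ is smooth since
$(\Sigma_i,S)\cong(\C^2,\C)$.

{\bf Step 3.} We show that every adapted complex $\CG$ is regular along $S$
near $x$. This is clear for $\CG_S$, so it suffices to consider
$\CG_{\Sigma_i\setminus S}$. Let $\nu\colon X\to\Sigma_i$ be the
normalization. It is a homeomorphism, because the topological manifold
$\Sigma_i$ is locally irreducible. Hence $X$ is smooth, and so is the curve
$S'=\nu^{-1}(S)$. The map $\nu\colon S'\to S$ is a holomorphic bijection of
smooth curves, and thus an isomorphism.

We have $\CG_{\Sigma_i\setminus S}=\nu_*\CG'$, where $\CG'$ is zero on $S'$
and locally constant on $X\setminus S'$. The microsupport of $\CG'$ lies in
the union of the zero section and $T^*_{S'}X$. By (F2), a covector in
$\MS(\nu_*\CG')$ over a point of $S$ vanishes on $d\nu(TS')=TS$, as
required.

The complexes $\Phi_f$, $\Q_\Sigma$ and $\CC_{\Sigma\setminus S}$ are
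adapted. By Lemma \ref{lemma:regular}, $\CC$ is locally constant on $S$
near $x$.
\end{proof}

\section{Zariski's conjecture for families}
\label{sec:Zariski}

\subsection{Topologically trivial stratifications}
\label{sec:strat}

Consider a complex analytic stratification of $V$ with smooth connected
strata, satisfying the frontier condition. We call it \emph{topologically
trivial} if the following holds at every point $x$ of every stratum $S$.
There are holomorphic coordinates $(y,t)$ centered at $x$ with $S=\{y=0\}$,
and a topological trivialization of $V$ over $t$ such that each leaf in $V$
lies in a single stratum.

Whitney stratifications are topologically trivial, and Hironaka proved that
the multiplicity is constant along their strata, \cite{Hi}. Topological
triviality is a strictly weaker condition, \cite{BS}. For hypersurfaces it
is nonetheless sufficient.

\begin{Theorem}
\label{thm:strat}
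Let $f$ be a holomorphic function in any number of variables, with critical
locus of any dimension. Then $\ord_xf$ is constant on every stratum of a
topologically trivial stratification of $V$.
\end{Theorem}

\begin{proof}
By \eqref{eq:mult}, it suffices to show that each $\CC=\CC_m(f)$ is locally
constant on the strata. We use descending induction on the dimension of a
stratum $S$. Let $x\in S$ and let $(y,t)$ be as in the definition. All
other strata near $x$ have larger dimension. Hence, near $x$, the complex
$\CC_{U\setminus S}$ is locally constant on the leaves.

Let $\ell$ be a non-zero linear function of $t$. By Lemma
\ref{lemma:top}(ii), the covector $d\ell$ lies neither in
$\MS(\CC_{U\setminus S})$ nor in $\Lambda_f$. By Theorem \ref{thm:SS}, it
does not lie in $\MS(\CC)$. Thus $d\ell\notin\MS(\CC_S)$. Every non-zero
covector on $S$ is the restriction of some $d\ell$. By (F2), $\CC$ is
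locally constant on $S$.
\end{proof}

\subsection{The multiplicity conjecture}
\label{sec:main}

A \emph{holomorphic family of germs} $f_t\colon(\C^n,0)\to(\C,0)$ is a
holomorphic function $F(y,t)=f_t(y)$ near the origin of $\C^n\times\C$,
with $F(0,t)=0$ and $f_0\not\equiv0$. It is \emph{topologically trivial} if
$V(F)$ has a topological trivialization over $t$. The trivialization is
only required to preserve the zero set. It need not preserve the other
level sets of $F$, or any stratification.

\begin{Theorem}[Multiplicity Conjecture for Families]
\label{thm:main}
Let $f_t\colon(\C^n,0)\to(\C,0)$ be a holomorphic family of germs. Assume
that
\begin{itemize}
\item[\rm(i)] the family is topologically trivial, and
\item[\rm(ii)] the critical locus of $f_0$ has dimension at most two.
\end{itemize}
Then $\ord_0f_t=\ord_0f_0$ for all small $t$. Moreover, for each $m$, the
compactly supported rational cohomology of the $m$th contact locus of $f_t$
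at the origin is independent of $t$ when $t$ is small. In particular, the
Milnor fibers of the initial forms of $f_t$ and $f_0$ have the same Betti
numbers.
\end{Theorem}

Condition (ii) holds automatically when $f_0$ is reduced and $n\leq4$.

We first place the theorem among earlier results. For deformations of
weighted homogeneous isolated singularities, equimultiplicity is due to
Greuel, \cite{Gr}, and O'Shea, \cite{OS}. For arbitrary isolated
singularities it is the theorem of \cite{FP}, which assumes only that the
Milnor number is constant and allows continuous families. Massey showed
that the problem for families of aligned singularities reduces to the
isolated case, \cite{Ma95}, and Eyral and Ruas studied families with
constant L\^e numbers, \cite{ER}. These reductions add high powers of
coordinates to $f_t$, and they need the resulting Milnor number to be
constant. Theorem \ref{thm:main} makes no assumption on L\^e numbers or on
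the way in which the critical locus varies. In particular, it covers the
holomorphic families of \cite{Fe} whose critical curve becomes singular at
$t=0$. Its last assertion is the rational homology version, for our
families, of the conjecture on initial forms made in \cite{BFLN}.

\begin{proof}[Proof of Theorem \ref{thm:main}]
Let $h$ be a trivialization, and fix $m$. By Lemma \ref{lemma:top}(ii),
$dt\notin\Lambda_F$ at the origin, so $F$ satisfies \eqref{eq:Thom}. We
apply Proposition \ref{prop:cont} to $\CC_m(F/t)$. Let
$L_\rho\subset\C^n$ be the slice $t=\delta$ of the closed ball of radius
$\rho$ in $\C^{n+1}$, and set $\CC=\CC_m(f_\delta)$. By (F1), for small
$\rho$ and $0<|\delta|\ll\rho$ we have isomorphisms
\begin{equation}
\label{eq:outer}
H^*\big(\CC_m(f_0)_0\big)\cong H^*(L_\rho;\CC)
\stackrel{\cong}{\longrightarrow}H^*(L_{\rho/4};\CC),
\end{equation}
the second of which is the restriction.

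We may assume that $h_t$ is defined on $B_{3\rho}\subset\C^n$ and that
$\Sigma(f_0)$ has dimension at most two in this ball. We may also assume
that the pair $(B_{3\rho},V(f_0)\cap B_{3\rho})$ is homeomorphic to the
cone over its boundary, by a homeomorphism preserving the distance to the
origin; see \cite{BV}. Dilations of the cone define a local flow on the
punctured open ball which preserves $V(f_0)$. Conjugating by $h_\delta$, we
obtain a local flow on the image of the punctured ball which preserves
$V(f_\delta)$. By Lemma \ref{lemma:top}(i), $h_\delta$ maps $\Sigma(f_0)$
onto $\Sigma(f_\delta)$, so the latter also has dimension at most two
there. By Proposition \ref{prop:flow}, the complex $h_\delta^*\CC$ is
locally constant on every ray of the cone, away from the vertex.

Let $0<\sigma<3\rho$. The set $B_\sigma\setminus\{0\}$ is fibered over a
sphere by the rays, which are half-open intervals. A locally constant
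complex on a half-open interval has no compactly supported cohomology.
Hence $H_c^*(B_\sigma\setminus\{0\};h_\delta^*\CC)=0$, and restriction to
the origin is an isomorphism
\begin{equation}
\label{eq:inner}
H^*\big(h_\delta(B_\sigma);\CC\big)
\stackrel{\cong}{\longrightarrow}H^*(\CC_0).
\end{equation}

As $\delta\to0$, the maps $h_\delta$ converge to the identity uniformly on
$B_{3\rho}$. So for small $\delta$,
$$
h_\delta(B_{2\rho})\supset L_\rho\supset h_\delta(B_{\rho/2})
\supset L_{\rho/4}.
$$
Consider the three corresponding restriction maps on cohomology with
coefficients in $\CC$. The composition of the first two is an isomorphism
by \eqref{eq:inner}. The composition of the last two is an isomorphism by
\eqref{eq:outer}. Thus all three are isomorphisms, and
$$
H^*\big(\CC_m(f_\delta)_0\big)\cong H^*\big(\CC_m(f_0)_0\big).
$$
This is the assertion about contact loci. Applying it for all
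$m\leq\ord_0f_0$ and using \eqref{eq:mult}, we obtain
$\ord_0f_\delta=\ord_0f_0$. The last assertion follows from
\eqref{eq:cone} and Poincar\'e duality.
\end{proof}

\begin{Remark}
\label{rmk:limits}
Condition (ii) is used only through Proposition \ref{prop:flow}, whose
proof relies on the two facts about surfaces recalled in Section
\ref{sec:constant}. Neither fact has a direct analogue in higher
dimensions. An extension of Proposition \ref{prop:flow} to arbitrary
critical loci would give the conjecture for all topologically trivial
families, with no change in the proof above. We do not know whether this
extension holds.
\end{Remark}

\end{document}
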